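\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\co}{\mathcal O}
\newcommand{\dd}{\mathsf d}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Isentropic gas dynamics with vacuum]{Fractional regularity for\\ isentropic gas dynamics with vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider bounded entropy solutions of the one-dimensional isentropic Euler system with adiabatic exponent $\ga\ge5/3$. We show that the density and the momentum belong locally to a Besov space $B^{s}_{1,\infty}$, with an explicit $s>0$ and with bounds depending only on the size of the solution. Vacuum is allowed. In this generality a regularizing effect was known only for $\ga=3$. The proof combines a positive interaction functional, built from entropies of Bessel type, with an exchange between frequency decay and negative powers of the density. As a consequence, large periodic solutions converge to their mean at an algebraic rate.
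\end{abstract}

\maketitle

\section{Introduction}

Let $\co$ be an open subset of the $(t,x)$-plane and let $\ga>1$. We study the isentropic Euler system
\begin{equation}\label{eq:euler}
\partial_t\rho+\partial_x(\rho u)=0,\qquad
\partial_t(\rho u)+\partial_x(\rho u^2+\kappa\rho^\ga)=0\qquad\text{in }\co,
\end{equation}
for a density $\rho\ge0$ and a velocity $u$. After rescaling $\rho$ we may take $\kappa=(\ga-1)^2/(4\ga)$. For bounded initial data of any size, \eqref{eq:euler} has a global bounded entropy solution. This is due to DiPerna \cite{Di} and Ding, Chen and Luo \cite{DCL} for $\ga\le5/3$, and to Lions, Perthame and Tadmor \cite{LPT} and Lions, Perthame and Souganidis \cite{LPS} in the remaining cases. These works rely on compensated compactness \cite{Ta}, which shows that bounded families of entropy solutions are relatively compact in $L^1_{\rm loc}$.

The compactness is obtained through Young measures and comes with no modulus. This leaves a basic question: does a bounded entropy solution of \eqref{eq:euler} have a positive amount of differentiability, however rough its initial data?

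For $\ga=3$ the answer has been known since \cite{LPT}. The kinetic formulation of \eqref{eq:euler} is then a free transport equation, so averaging lemmas apply. Jabin and Perthame \cite{JP} obtained in this way any order of differentiability below $1/4$. Finer properties, again for $\ga=3$, are established in \cite{Gd,AMT}. When $\ga\neq3$ the kinetic transport speed involves the unknown $u$, and this method breaks down. The closest result to ours is due to Golse \cite{Go1,Go2}, who made the div--curl lemma quantitative and proved a Besov estimate of order $1/4$ for $1<\ga<3$. He assumes that the density is bounded below and that the production of every smooth entropy is controlled, including those which do not vanish at vacuum. The existence theory supplies neither property. To our knowledge, no regularity of positive order has been available for general bounded entropy solutions with any $\ga\ne3$.

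We answer the question for all $\ga\ge5/3$, a range which contains the monatomic gas and the shallow water equations. The difficulty at vacuum is that the entropies behave there like powers of $\rho$. Our way of dealing with it resembles an idea of Le\'on, Nualart and Tindel \cite{LNT}, who faced a power nonlinearity $|y|^{\varkappa}$ inside a Young integral. They recover the missing regularity at the price of a negative power of $|y|$ \cite[Lemma 2.3]{LNT}. This price is paid either by an integrability assumption \cite[Proposition 2.4]{LNT} or by the smallness of the coefficient near zero \cite[Section 4]{LNT}. Here the analogue of the Young integral is the div--curl pairing of an entropy of frequency $k$ with its flux. Setting $c=\rho^{(\ga-1)/2}$, there are two regimes:

\noindent\textit{(i)} When $kc\gg1$ the entropy decays in $k$, and each factor $k^{-1}$ costs a factor $c^{-1}$.

\noindent\textit{(ii)} When $kc\lesssim1$ there is no decay. However, the entropy is bounded by $\rho$, which is then itself a negative power of $k$.

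\noindent This exchange must be combined with a superposition of frequencies that has a sign, and finding one is the main new step. The argument runs as follows.

\noindent\textbf{(1)} We integrate the div--curl expression of two states over all frequencies, with the weight $k^{2/(\ga-1)}$. The result is computed in terms of Legendre functions. For $\ga\ge5/3$ it dominates a distance between the two states, uniformly up to vacuum (Proposition \ref{prop:positive}).

\noindent\textbf{(2)} We cut the frequencies at a level $\La$, estimate the error and the entropy production by means of (i) and (ii), and optimize in $\La$. For every bounded entropy solution and every compact $K\subset\co$, this gives
\begin{equation}\label{eq:intro}
\int_K |\delta_h\rho|+|\delta_h(\rho u)|\ \lesssim\ |h|^{s_\ga},
\qquad
s_\ga=\begin{cases}\dfrac{2(\ga-1)}{7\ga-5},& \frac53\le\ga\le3,\\[3mm]
\dfrac{2}{3\ga-1},&\ga\ge3,\end{cases}
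\end{equation}
for small increments $h\in\R^2$ (Theorem \ref{thm:main}). Thus $s_{5/3}=1/5$, $s_2=2/9$ and $s_3=1/4$.

\noindent\textbf{(3)} For vanishing viscosity limits, the exponent improves when a negative power of $\rho$ is integrable against the viscous dissipation. Away from vacuum it reaches $1/3$ (Corollary \ref{cor:viscous}). We also show that periodic entropy solutions of any size relax to their mean at an algebraic rate (Corollary \ref{cor:decay}).

Two points are not settled here. The range $1<\ga<5/3$ remains open, and Remark \ref{rem:fail} shows where our argument stops. We also do not claim that $s_\ga$ is optimal.

Section \ref{sec:functional} constructs the interaction functional and contains no analysis of \eqref{eq:euler}. Section \ref{sec:regularity} proves the regularity estimates, and Section \ref{sec:applications} gives the two applications.

\smallskip
\noindent\textbf{Notations:} We write $z=(t,x)$ and $\delta_hf(z)=f(z+h)-f(z)$. The total variation of a measure $\mu$ is $|\mu|$. The relation $a\lesssim b$ means $a\le Cb$, where $C$ depends only on $\ga$, on the bound $M$ for the states, and on the other fixed data of the statement at hand. It never depends on $k$, $\La$ or $h$.

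\section{A positive interaction functional}\label{sec:functional}

This section concerns pairs of constant states. We first recall the entropies of \eqref{eq:euler}, then compute the kernel of our functional, and finally truncate it in frequency.

\subsection{Elements of entropy theory}
Set
\[
\theta=\frac{\ga-1}2,\qquad \nu=\frac1{\ga-1},\qquad \la=\nu-\frac12,\qquad c=\rho^\theta,
\]
so that $2\nu\theta=1$ and $\rho=c^{2\nu}$. The following assumption is in force throughout.

\begin{hypothesis}\label{hyp:gamma}
We have $\ga\ge5/3$, that is, $-\frac12<\la\le1$.
\end{hypothesis}

A state is a pair $U=(\rho,m)$ with $m=\rho u$, and we put $u=0$ when $\rho=0$. We say that $U$ is bounded by $M$ if $|u|\le M$ and $c\le M$. Let $\mathsf p$ be the probability measure on $(-1,1)$ with density proportional to $(1-y^2)^\la$. According to \cite{LPT}, each $g\in C^2(\R)$ generates an entropy--flux pair of \eqref{eq:euler}, called a weak entropy pair, by
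\[
\eta^g(U)=\rho\int g(u+yc)\,\mathsf p(dy),\qquad
q^g(U)=\rho\int (u+\theta yc)\,g(u+yc)\,\mathsf p(dy).
\]
The choices $g(v)=1$ and $g(v)=v$ give back the two equations in \eqref{eq:euler}. The choice $g_*(v)=v^2/2$ gives the energy $\eta_*=\frac12\rho u^2+\frac{\kappa}{\ga-1}\rho^\ga$.

We shall use $g(v)=e^{ikv}$ with $k>0$. By Poisson's integral for the Bessel function $J_\nu$,
\[
j(r):=\int e^{iry}\,\mathsf p(dy)=\Gamma(\nu+1)\,(2/r)^\nu J_\nu(r).
\]
The corresponding pair is therefore
\begin{equation}\label{eq:etak}
\eta_k=\rho\, e^{iku}j(kc),\qquad q_k=\rho\, e^{iku}\big(u\,j(kc)-i\theta c\,j'(kc)\big).
\end{equation}
Recall that $j'(r)=-\Gamma(\nu+1)(2/r)^\nu J_{\nu+1}(r)$, and that $J_\nu(r)$ and $J_{\nu+1}(r)$ are $O(r^{-1/2})$ at infinity. Together with Bessel's equation, this gives, for $r>0$,
\begin{equation}\label{eq:j}
j''+\frac{2\nu+1}{r}j'+j=0,\qquad |j(r)|+|j'(r)|\lesssim(1+r)^{-\la-1}.
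\end{equation}
For $\La\ge1$, the part of a state which is not seen by frequencies below $\La$ is measured by
\[
e_\La(c)=\int_0^\infty k^{2\nu-1}\rho^2j(kc)^2\,\min(1,k^2/\La^2)\,dk .
\]
The next lemma is the exchange described in the introduction.

\begin{lemma}\label{lem:trade}
Let $U$ be a state bounded by $M$, with $\rho>0$. For $0\le\beta\le\la+1$ and $0\le\sigma\le1$,
\[
|\eta_k(U)|+|q_k(U)|\lesssim c^{2\nu-\beta}(1+k)^{-\beta},
\qquad
e_\La(c)\lesssim c^{2\nu-\sigma}\La^{-\sigma}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:etak} and \eqref{eq:j} we have $|\eta_k|+|q_k|\lesssim c^{2\nu}(1+kc)^{-\beta}$. Since $c(1+k)\le(1+M)(1+kc)$, the first bound follows. Next, the substitution $r=kc$ gives
\[
e_\La(c)=\rho\int_0^\infty r^{2\nu-1}j(r)^2\min\big(1,r^2/(\La c)^2\big)\,dr .
\]
The function $r^{2\nu-1}j(r)^2$ is integrable, and it is $\lesssim r^{-2}$ by \eqref{eq:j}. Hence $e_\La(c)\lesssim\rho\min(1,(\La c)^{-1})\le\rho\,(\La c)^{-\sigma}$.
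\end{proof}

\subsection{The interaction kernel}
Consider two states $U_1,U_2$. We denote by $c_+$ and $c_-$ the larger and the smaller of $c_1,c_2$, and we set
\[
\rho_\pm=c_\pm^{2\nu},\qquad \rho_{12}=\tfrac12(\rho_1+\rho_2),\qquad \ell=c_+-c_-,\qquad L=c_++c_- .
\]
The two states will be compared through
\[
\dd(U_1,U_2)=\rho_+\min\Big(1,\frac{|c_1-c_2|+|u_1-u_2|}{c_+}\Big),
\]
with $\dd=0$ if $c_+=0$. Observe that $\rho_+-\rho_-\le\max(1,2\nu)\,\rho_+\ell/c_+$. For states bounded by $M$ we also have $\rho_+|u_1-u_2|\le2M\,\dd(U_1,U_2)$. Consequently
\begin{equation}\label{eq:d}
|\rho_1-\rho_2|+|m_1-m_2|\lesssim\dd(U_1,U_2).
\end{equation}

In the rest of this subsection we assume $c_->0$. Put $F(k)=\rho_1\rho_2\,j(kc_1)j(kc_2)$ and $A=2\nu\,4^{-\nu}\Gamma(\nu+1)^{-2}$. For $\xi\in\R$, define
\begin{equation}\label{eq:E}
E(\xi)=A\int_0^\infty k^{2\nu-1}F(k)\cos(k\xi)\,dk
=2\nu(c_1c_2)^\nu\int_0^\infty J_\nu(kc_1)J_\nu(kc_2)\cos(k\xi)\,\frac{dk}k .
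\end{equation}
The integral converges absolutely, so $E$ is even, continuous, and tends to $0$ at infinity.

To compute $E$ we need some classical facts. By \cite[\S13.42 and \S13.22]{Wa},
\begin{align}
\int_0^\infty J_\nu(kc_1)J_\nu(kc_2)\,\frac{dk}k&=\frac1{2\nu}\Big(\frac{c_-}{c_+}\Big)^\nu,\label{eq:W1}\\
\int_0^\infty e^{-pk}J_\nu(kc_1)J_\nu(kc_2)\,dk&=\frac1{\pi\sqrt{c_1c_2}}\,Q_\la\Big(\frac{p^2+c_1^2+c_2^2}{2c_1c_2}\Big),\qquad\operatorname{Re}p>0.\label{eq:W2}
\end{align}
Here $Q_\la$ is the Legendre function of the second kind; see \cite[Chapter 3]{Er}. It is holomorphic off $(-\infty,1]$, and on $(1,\infty)$ it is positive and decreasing. On bounded sets it satisfies $|Q_\la(\zeta)|\lesssim1+|\log|\zeta^2-1||$. Its boundary values from the lower half-plane are given by
\begin{equation}\label{eq:cut}
\im Q_\la(y-i0)=\begin{cases}0,&y>1,\\ \frac\pi2\,P\big(\frac{1-y}2\big),&-1<y<1,\\ -\sin(\pi\la)\,Q_\la(-y),&y<-1,\end{cases}
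\end{equation}
where $P(r)$ is the Legendre function of the first kind evaluated at $1-2r$, namely
\begin{equation}\label{eq:P}
P(r)=\sum_{n\ge0}\frac{(-\la)_n(\la+1)_n}{(n!)^2}\,r^n,\qquad 0\le r<1,
\end{equation}
with $(a)_n=a(a+1)\cdots(a+n-1)$.

\begin{lemma}\label{lem:E}
The function $E$ is locally absolutely continuous and $E(0)=\rho_-$. With the notation $r(\xi)=(\xi^2-\ell^2)/(4c_1c_2)$, we have
\[
-E'(\xi)=\begin{cases}0,&0<\xi<\ell,\\
\nu(c_1c_2)^\la\,P(r(\xi)),&\ell<\xi<L,\\
-\frac{2\nu}\pi\sin(\pi\la)\,(c_1c_2)^\la\,Q_\la(2r(\xi)-1),&\xi>L.\end{cases}
\]
\end{lemma}

\begin{proof}
The value at $0$ follows from \eqref{eq:W1}. Let $E^\ep$ be defined as in \eqref{eq:E}, with an additional factor $e^{-\ep k}$ under the integral. Then $E^\ep\to E$ uniformly as $\ep\downarrow0$. For $\xi>0$, formula \eqref{eq:W2} with $p=\ep-i\xi$ gives
\[
-(E^\ep)'(\xi)=\frac{2\nu}\pi(c_1c_2)^\la\,\im Q_\la(\zeta_\ep),\qquad
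\zeta_\ep=\frac{(\ep-i\xi)^2+c_1^2+c_2^2}{2c_1c_2}.
\]
The point $\zeta_\ep$ lies in the lower half-plane and tends to $y=1-2r(\xi)$. Moreover
\[
|\zeta_\ep^2-1|=\frac{|p^2+\ell^2|\,|p^2+L^2|}{4c_1^2c_2^2}\ge\frac{|\xi^2-\ell^2|\,|\xi^2-L^2|}{4c_1^2c_2^2}.
\]
The logarithmic bound on $Q_\la$ thus provides a locally integrable majorant for $(E^\ep)'$. We conclude by dominated convergence and \eqref{eq:cut}, since $r(\ell)=0$ and $r(L)=1$.
\end{proof}

The three cases in Lemma \ref{lem:E} have a simple meaning when $\xi=|u_2-u_1|$: the intervals $[u_i-c_i,u_i+c_i]$ are respectively nested, overlapping, or disjoint. We can now prove the inequality on which the paper rests.

\begin{proposition}\label{prop:positive}
Set $G(\xi)=E(\xi)-(1-\theta)\,\xi E'(\xi)$ and $\vartheta=\min(\theta,1)$. Under Hypothesis \ref{hyp:gamma}:

\noindent\emph{(i)} For almost every $\xi\in\R$ we have $\rho_{12}-G(\xi)\ge\vartheta\,(\rho_{12}-E(\xi))$.

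\noindent\emph{(ii)} We have $\rho_{12}-E(u_2-u_1)\gtrsim\dd(U_1,U_2)$.
\end{proposition}

\begin{proof}
Since $E$ and $G$ are even, we take $\xi>0$. Note that $L=\ell+2c_-$.

\smallskip
\noindent\emph{Step 1: The case $-\frac12<\la<0$.} Here $\theta>1$. All the coefficients in \eqref{eq:P} are positive, so $P\ge1$, and $\sin(\pi\la)<0$. Lemma \ref{lem:E} shows that $E'\le0$ on $(0,\infty)$. Hence $G\le E$, which is (i). Integrating $E'$, we also get
\begin{equation}\label{eq:Eupper}
E(\xi)\le\rho_--b\,\min\big((\xi-\ell)_+,\,2c_-\big)
\end{equation}
with $b=\nu(c_1c_2)^\la$.

\smallskip
\noindent\emph{Step 2: The case $0\le\la\le1$.} Now $\theta\le1$, and (i) follows once we show
\begin{equation}\label{eq:tangent}
-\xi E'(\xi)\le\rho_{12}-E(\xi).
\end{equation}
For $\xi<\ell$ this is clear, since $E'=0$ and $E=\rho_-$. For $\xi>L$ we have $E'\ge0$, because $\sin(\pi\la)\ge0$. As $E$ vanishes at infinity, it follows that $E\le0$ on $[L,\infty)$, and \eqref{eq:tangent} holds there too.

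Let $\ell<\xi<L$. For $n\ge1$ the symbol $(-\la)_n$ is nonpositive, because $0\le\la\le1$. So $P$ is nonincreasing and $P\le1$. Write $c_+/c_-=e^{2\tau}$. Since $2\nu\ge1$,
\[
\rho_{12}-\rho_-=(c_1c_2)^\nu\sinh(2\nu\tau)\ge2\nu(c_1c_2)^\nu\sinh\tau=\nu(c_1c_2)^\la\,\ell .
\]
By Lemma \ref{lem:E} and the monotonicity of $P$, we obtain
\begin{align*}
\rho_{12}-E(\xi)&\ge\nu(c_1c_2)^\la\Big(\ell+\int_\ell^\xi P(r(y))\,dy\Big)\\
&\ge\nu(c_1c_2)^\la\big(\ell+(\xi-\ell)P(r(\xi))\big)
\ge\nu(c_1c_2)^\la\,\xi\,P(r(\xi)).
\end{align*}
The last expression equals $-\xi E'(\xi)$, so \eqref{eq:tangent} is proved.

We have also shown that $E$ is convex on $[\ell,L]$, with $E(\ell)=\rho_-$, and that $E\le0$ on $[L,\infty)$. Therefore \eqref{eq:Eupper} holds in this case as well, with $b=\rho_-/(2c_-)=\frac12c_-^{2\la}$.

\smallskip
\noindent\emph{Step 3: Proof of (ii).} Take $\xi=|u_2-u_1|$. In both cases \eqref{eq:Eupper} gives
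\[
\rho_{12}-E(\xi)\ge\tfrac12(\rho_+-\rho_-)+b\,\min\big((\xi-\ell)_+,2c_-\big).
\]
If $c_-\le c_+/2$, the first term is $\gtrsim\rho_+\ge\dd(U_1,U_2)$. Otherwise $b\gtrsim c_+^{2\la}$, $\rho_+-\rho_-\gtrsim c_+^{2\la}\ell$ and $2c_-\ge c_+$. The right-hand side is then $\gtrsim c_+^{2\la}\min(\max(\ell,\xi),c_+)$, which is at least $\frac12\dd(U_1,U_2)$.
\end{proof}

\begin{remark}\label{rem:fail}
The threshold $5/3$ cannot be lowered in Proposition \ref{prop:positive}. If $1<\la<2$, then $P(r)\to+\infty$ as $r\to1$, so that $\rho_{12}-G(\xi)\to-\infty$ as $\xi\uparrow L$. For $\ga=7/5$ and $c_1=c_2=1$, Lemma \ref{lem:E} gives $\rho_{12}-G(2^-)=-3$.
\end{remark}

\subsection{The functional with a frequency cut-off}
For $k>0$ and $\La\ge1$, define
\begin{align*}
R_k(U_1,U_2)&=\im\Big[\overline{\big(\eta_k(U_2)-\eta_k(U_1)\big)}\,\big(q_k(U_2)-q_k(U_1)\big)\Big],\\
R^\La(U_1,U_2)&=\int_0^\infty\omega_\La(k)\,R_k(U_1,U_2)\,dk,\qquad
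\omega_\La(k)=A\,k^{2\nu}e^{-k^2/\La^2}.
\end{align*}
Formally, $R^\La$ converges to $\rho_{12}-G(u_2-u_1)$ as $\La\to\infty$. Since $G$ is discontinuous and may be unbounded, this convergence is not uniform. A one-sided estimate survives nevertheless, because the cut-off acts on $G$ as a convolution with a positive kernel.

\begin{proposition}\label{prop:cutoff}
For all states $U_1,U_2$, possibly equal to vacuum, and all $\La\ge1$,
\[
R^\La(U_1,U_2)\ge C^{-1}\dd(U_1,U_2)-C\big(e_\La(c_1)+e_\La(c_2)\big),
\]
where $C$ depends only on $\ga$.
\end{proposition}

\begin{proof}
Let $S_k(U_1,U_2)=\im\big[\overline{\eta_k(U_1)}q_k(U_2)+\overline{\eta_k(U_2)}q_k(U_1)\big]$ and $S^\La=\int_0^\infty\omega_\La S_k\,dk$. Expanding the product in $R_k$, we find
\begin{equation}\label{eq:RS}
R^\La(U_1,U_2)=\tfrac12S^\La(U_1,U_1)+\tfrac12S^\La(U_2,U_2)-S^\La(U_1,U_2).
\end{equation}

\noindent\emph{Step 1: Computation of $S^\La$.} Assume $c_->0$ and set $\xi=u_2-u_1$. From \eqref{eq:etak},
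\begin{align*}
S_k(U_1,U_2)&=\xi\sin(k\xi)F(k)-\theta\cos(k\xi)F'(k)\\
&=(1-\theta)\,\xi\sin(k\xi)F(k)-\theta\,\partial_k\big[\cos(k\xi)F(k)\big].
\end{align*}
Let $\vp$ be the centered Gaussian density of variance $2\La^{-2}$, and let
\[
E_\La(\xi)=(E*\vp)(\xi)=A\int_0^\infty k^{2\nu-1}e^{-k^2/\La^2}F(k)\cos(k\xi)\,dk .
\]
We have $\omega_\La(0)=0$ and, since $2\nu\theta=1$,
\[
\theta\,\omega_\La'(k)=Ak^{2\nu-1}e^{-k^2/\La^2}\big(1-2\theta k^2\La^{-2}\big).
\]
An integration by parts in $k$ thus yields
\begin{equation}\label{eq:S1}
S^\La(U_1,U_2)=E_\La(\xi)+2\theta\La^{-2}E_\La''(\xi)-(1-\theta)\,\xi E_\La'(\xi).
\end{equation}
On the other hand $y\vp(y)=-2\La^{-2}\vp'(y)$. Hence the convolution of $\xi\mapsto\xi E'(\xi)$ with $\vp$ equals $\xi E_\La'+2\La^{-2}E_\La''$, and \eqref{eq:S1} can be rewritten as
\begin{equation}\label{eq:S2}
S^\La(U_1,U_2)=(G*\vp)(\xi)+2\La^{-2}E_\La''(\xi).
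\end{equation}

\noindent\emph{Step 2: Bounds.} Both $1-e^{-r}$ and $re^{-r}$ are at most $\min(1,r)$, and $2|F(k)|\le\rho_1^2j(kc_1)^2+\rho_2^2j(kc_2)^2$. Therefore
\begin{equation}\label{eq:err}
\|E-E_\La\|_\infty+\La^{-2}\|E_\La''\|_\infty\lesssim e_\La(c_1)+e_\La(c_2).
\end{equation}
Apply \eqref{eq:S1} and \eqref{eq:err} to the pair $(U_i,U_i)$, for which $\xi=0$ and $E(0)=\rho_i$. This gives
\begin{equation}\label{eq:diag}
S^\La(U_i,U_i)\ge\rho_i-Ce_\La(c_i).
\end{equation}
For the pair $(U_1,U_2)$, Proposition \ref{prop:positive}(i) reads $G\le(1-\vartheta)\rho_{12}+\vartheta E$. We convolve with $\vp\ge0$ and use \eqref{eq:S2} and \eqref{eq:err}, which gives
\[
S^\La(U_1,U_2)\le(1-\vartheta)\rho_{12}+\vartheta E(\xi)+C\big(e_\La(c_1)+e_\La(c_2)\big).
\]
Inserting these bounds in \eqref{eq:RS}, we get
\[
R^\La(U_1,U_2)\ge\vartheta\big(\rho_{12}-E(\xi)\big)-C\big(e_\La(c_1)+e_\La(c_2)\big),
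\]
and Proposition \ref{prop:positive}(ii) applies.

Finally, if $c_-=0$ then $S^\La(U_1,U_2)=0$ and $\dd(U_1,U_2)=\rho_+$. The claim then follows from \eqref{eq:RS} and \eqref{eq:diag}.
\end{proof}

\section{Regularity of entropy solutions}\label{sec:regularity}

We now evaluate $R^\La$ on the two states $U(z)$ and $U(z+h)$. Proposition \ref{prop:cutoff} bounds it from below, and the equations will bound its integral from above.

\subsection{Setting}
Let $U$ be a measurable function on $\co$ whose values are states bounded by $M$. For $g\in C^2(\R)$ and $k>0$, define the distributions
\[
\mu^g=\partial_t\eta^g(U)+\partial_xq^g(U),\qquad \mu_k=\partial_t\eta_k(U)+\partial_xq_k(U).
\]
Following \cite{LPT,LPS}, we call $U$ an \emph{entropy solution} of \eqref{eq:euler} if $\mu^g\le0$ for every convex $g\in C^2(\R)$. Applied to affine $g$, this says in particular that $U$ is a weak solution. All we need from this definition is the following property, with $\alpha=0$.

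\begin{hypothesis}\label{hyp:production}
There is $\alpha\in[0,\la+1]$ such that the $\mu_k$ are complex measures and, for each compact $K\subset\co$,
\[
|\mu_k|(K)\le C_K(1+k)^{2-\alpha},\qquad k>0.
\]
\end{hypothesis}

\begin{lemma}\label{lem:production}
An entropy solution bounded by $M$ satisfies Hypothesis \ref{hyp:production} with $\alpha=0$, and $C_K$ depends only on $\ga$, $M$, $K$ and $\co$.
\end{lemma}

\begin{proof}
The distribution $D=-\mu^{g_*}$ is nonnegative, so it is a measure. Testing it against a fixed nonnegative cut-off function equal to $1$ on $K$ gives $D(K)\lesssim1$. If $g$ is real and $|g''|\le k^2$, then $k^2g_*\pm g$ are convex. Hence $\pm\mu^g\le k^2D$. Taking $g(v)=\cos(kv)$ and $g(v)=\sin(kv)$, we get $|\mu_k|\le2k^2D$.
\end{proof}

\subsection{A bilinear estimate}
The following quantitative div--curl lemma is a variant of the interaction estimates in \cite{Go1,GP}. We include its short proof.

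\begin{lemma}\label{lem:divcurl}
Let $V=(V_0,V_1):\R^2\to\mathbb C^2$ be bounded and compactly supported. Suppose that $\dv V=\partial_tV_0+\partial_xV_1$ is a finite measure. Then for all $h\in\R^2$,
\[
\Big|\int_{\R^2}\im\big(\overline{\delta_hV_0}\,\delta_hV_1\big)\,dz\Big|\lesssim|h|\,\|V\|_\infty\,|\dv V|(\R^2).
\]
\end{lemma}

\begin{proof}
Mollification does not increase the right-hand side and converges in $L^2$, so we may assume that $V$ is smooth. For $y=(y_0,y_1)$ put $W=\overline{V(\cdot+y)}$ and $f(y)=\int(W_0V_1-W_1V_0)\,dz$. Then
\[
2i\int\im\big(\overline{\delta_hV_0}\,\delta_hV_1\big)\,dz=2f(0)-f(h)-f(-h).
\]
Differentiating under the integral and integrating by parts, we find
\[
\partial_{y_0}f=\int(V_1\dv W+W_1\dv V)\,dz,\qquad
\partial_{y_1}f=-\int(V_0\dv W+W_0\dv V)\,dz .
\]
So $f$ is Lipschitz, with constant $\lesssim\|V\|_\infty\|\dv V\|_{L^1}$.
\end{proof}

\subsection{Besov regularity}
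We first treat a general $\alpha$, which will be needed in Section \ref{sec:applications}.

\begin{proposition}\label{prop:besov}
Assume Hypothesis \ref{hyp:gamma}, and let $U$ be bounded by $M$ and satisfy Hypothesis \ref{hyp:production}. Set
\begin{equation}\label{eq:s}
s=\frac1{\la+4-\alpha}\quad\text{if $\ga\le3$ or $\operatorname{ess\,inf}\rho>0$},\qquad
s=\frac{2\nu}{2\nu+3-\alpha}\quad\text{otherwise}.
\end{equation}
For every compact $K\subset\co$ there is $h_0>0$, depending only on $K$ and $\co$, such that
\[
\int_K\dd\big(U(z),U(z+h)\big)\,dz\lesssim|h|^s,\qquad|h|\le h_0 .
\]
The implicit constant depends on $\ga$, $M$, $K$, $\co$ and the constants in Hypothesis \ref{hyp:production}. It depends on $\operatorname{ess\,inf}\rho$ only when the first formula in \eqref{eq:s} is used with $\ga>3$.
\end{proposition}

\begin{proof}
\emph{Step 1: Paying for the negative powers.} In the first case of \eqref{eq:s} take $(\beta,\sigma)=(\la+1,1)$. In the second case $2\nu<1$, and we take $\beta=\sigma=2\nu$. These values are admissible in Lemma \ref{lem:trade}. The powers $c^{2\nu-\beta}$ and $c^{2\nu-\sigma}$ are bounded: they both equal $c^\la$ and $c^{2\la}$ respectively in the first case, and $1$ in the second. All the quantities in that lemma vanish at vacuum. Hence, almost everywhere in $\co$,
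\begin{equation}\label{eq:bk}
|\eta_k(U)|+|q_k(U)|\lesssim(1+k)^{-\beta},\qquad e_\La(c)\lesssim\La^{-\sigma}.
\end{equation}

\noindent\emph{Step 2: A single frequency.} Choose $h_0\le1$ and $\psi\in C_c^\infty(\co)$ with $0\le\psi\le1$, such that $\psi=1$ at all points within distance $h_0$ of $K$. Extend $U$ by vacuum outside $\co$, and use a superscript $h$ for translation by $h$. Write $\eta=\eta_k(U)$ and $q=q_k(U)$. The field $V=(\psi\eta,\psi q)$ has divergence $\psi\mu_k+\eta\,\partial_t\psi+q\,\partial_x\psi$. Since $\alpha\le2$, its total mass is $\lesssim(1+k)^{2-\alpha}$. We also have the identity
\[
\overline{\delta_h(\psi\eta)}\,\delta_h(\psi q)=\psi\psi^h\,\overline{\delta_h\eta}\,\delta_hq+(\delta_h\psi)\,\delta_h\big(\psi\,\overline\eta\,q\big).
\]
By \eqref{eq:bk}, the integral of the last term is $O(|h|(1+k)^{-2\beta})$. Lemma \ref{lem:divcurl} therefore gives
\begin{equation}\label{eq:single}
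\Big|\int\psi\psi^h\,R_k(U,U^h)\,dz\Big|\lesssim|h|\,(1+k)^{2-\alpha-\beta}.
\end{equation}

\noindent\emph{Step 3: Summation.} Set $N=2\nu-\beta+3-\alpha$, and note that $N\ge2$ in both cases. Multiply \eqref{eq:single} by $\omega_\La(k)$ and integrate in $k$. By Fubini's theorem, for $\La\ge1$,
\[
\Big|\int\psi\psi^h\,R^\La(U,U^h)\,dz\Big|\lesssim|h|\,\La^N .
\]
The weight $\psi\psi^h$ is nonnegative, and it equals $1$ on $K$ when $|h|\le h_0$. Proposition \ref{prop:cutoff} and \eqref{eq:bk} now yield
\[
\int_K\dd(U,U^h)\,dz\lesssim|h|\,\La^N+\La^{-\sigma}.
\]
The choice $\La=|h|^{-1/(N+\sigma)}$ gives the exponent $\sigma/(N+\sigma)$, which is the number $s$ in \eqref{eq:s}.
\end{proof}

Our main result is the case $\alpha=0$.

\begin{theorem}\label{thm:main}
Let $\ga\ge5/3$, and let $s_\ga$ be as in \eqref{eq:intro}. For every $M>0$ and every compact $K\subset\co$ there are $C,h_0>0$ with the following property. Any entropy solution of \eqref{eq:euler} in $\co$ which is bounded by $M$ satisfies
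\[
\int_K\big(|\delta_h\rho|+|\delta_h(\rho u)|\big)\,dt\,dx\le C\,|h|^{s_\ga},\qquad h\in\R^2,\ |h|\le h_0 .
\]
In particular $\rho$ and $\rho u$ belong to $B^{s_\ga}_{1,\infty,\rm loc}(\co)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:production} we may apply Proposition \ref{prop:besov} with $\alpha=0$. We use the first formula in \eqref{eq:s} when $\ga\le3$, and the second one, whose proof needs no lower bound on $\rho$, when $\ga>3$. Since
\[
\frac1{\la+4}=\frac{2(\ga-1)}{7\ga-5},\qquad\frac{2\nu}{2\nu+3}=\frac2{3\ga-1},
\]
the claim follows from \eqref{eq:d}.
\end{proof}

\begin{remark}
The proof does not use the compactness theorems of \cite{Di,DCL,LPT,LPS}. By the Riesz--Fr\'echet--Kolmogorov criterion, it gives a new proof, free of Young measures, that bounded families of entropy solutions are relatively compact in $L^1_{\rm loc}$ for $\ga\ge5/3$.
\end{remark}

\section{Application to viscous limits and periodic flows}\label{sec:applications}

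Consider first the viscous approximation used in \cite{Di,LPS},
\begin{equation}\label{eq:viscous}
\partial_t\rho+\partial_xm=\ep\,\partial_x^2\rho,\qquad
\partial_tm+\partial_x\big(m^2/\rho+\kappa\rho^\ga\big)=\ep\,\partial_x^2m .
\end{equation}
Here a negative power of the density can be paid for by an integrability condition, in analogy with \cite[Proposition 2.4]{LNT}.

\begin{corollary}\label{cor:viscous}
Let $\ga\ge5/3$. Let $U^\ep$ be smooth solutions of \eqref{eq:viscous} in $\co$, bounded by $M$ and with $\rho^\ep>0$, which converge almost everywhere to $U$ along a sequence $\ep\to0$. Suppose that for some $\alpha\in[0,\la+1]$ and every compact $K\subset\co$,
\begin{equation}\label{eq:negative}
\sup_\ep\ \ep\int_K(c^\ep)^{-\alpha}\,\rho^\ep\big(|\partial_xu^\ep|^2+|\partial_xc^\ep|^2\big)\,dt\,dx<\infty .
\end{equation}
Then $\rho,m\in B^s_{1,\infty,\rm loc}(\co)$, with $s$ given by \eqref{eq:s}. If the $\rho^\ep$ are bounded below uniformly in $\ep$, then \eqref{eq:negative} holds with $\alpha=\la+1$, and $s=1/3$.
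\end{corollary}

\begin{proof}
We omit the superscript $\ep$. Any smooth entropy pair satisfies
\begin{equation}\label{eq:balance}
\partial_t\eta(U)+\partial_xq(U)=\ep\,\partial_x^2\eta(U)-\ep\,\nabla^2\eta(U_x,U_x),
\end{equation}
where the Hessian is taken in $(\rho,m)$. If $\eta=\rho\,\Sigma(u,c)$, the chain rule gives
\[
\nabla^2\eta(U_x,U_x)=\rho\Big[\Sigma_{uu}u_x^2+2\Sigma_{uc}u_xc_x+\Big(\Sigma_{cc}+\frac{2\nu+1}c\Sigma_c\Big)c_x^2\Big].
\]
For $\Sigma=e^{iku}j(kc)$, the differential equation in \eqref{eq:j} turns this into
\[
\nabla^2\eta_k(U_x,U_x)=k^2\rho\,e^{iku}\big[-j(kc)(u_x^2+c_x^2)+2i\,j'(kc)\,u_xc_x\big].
\]
By the bound in \eqref{eq:j}, its modulus is $\lesssim k^{2-\alpha}c^{-\alpha}\rho\,(u_x^2+c_x^2)$. The functions $\eta_k$ and $q_k$ are continuous in $(\rho,m)$ on the set of states bounded by $M$. Letting $\ep\to0$ in \eqref{eq:balance} and using \eqref{eq:negative}, we see that the limit satisfies Hypothesis \ref{hyp:production}. Proposition \ref{prop:besov} and \eqref{eq:d} give the first assertion.

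For the energy we have $\nabla^2\eta_*(U_x,U_x)=\rho(u_x^2+c_x^2)$. Testing \eqref{eq:balance} against a cut-off function then shows that \eqref{eq:negative} always holds with $\alpha=0$. Under a uniform lower bound on the density it holds for every $\alpha$, and $\alpha=\la+1$ gives $s=1/3$.
\end{proof}

\begin{remark}
Suppose more generally that $U$ stays in a compact subset of $\{\rho>0\}$, and that the production of each entropy is locally bounded by its $C^2$ norm on that set. This is the kind of solution considered in \cite{Go1,Go2}. By \eqref{eq:j} the $C^2$ norm of $\eta_k$ is $\lesssim(1+k)^{1-\la}$, so Hypothesis \ref{hyp:production} holds with $\alpha=\la+1$. For $\ga\ge5/3$ the order of differentiability in $L^1$ is thus raised from $1/4$ to $1/3$. For scalar conservation laws with finite entropy production, $1/3$ is the optimal order \cite{DW,GP}.
\end{remark}

We finally turn to periodic flows. Glimm and Lax \cite{GL} proved decay at rate $1/t$ for the solutions that they construct from data of small oscillation. For large data, Chen and Frid \cite{CF} deduced decay from compactness by a scaling argument, which gives no rate. The same scaling turns Theorem \ref{thm:main} into a rate.

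\begin{corollary}\label{cor:decay}
Let $\ga\ge5/3$, and let $U$ be an entropy solution on $(0,\infty)\times\R$ which is $1$-periodic in $x$ and bounded by $M$. Let $\langle U\rangle$ be its mean over a period, which is constant in time. Then, for all integers $n\ge1$ and almost all $t>0$,
\[
\frac1n\int_n^{2n}\|U(t)-\langle U\rangle\|_{L^1(0,1)}\,dt\lesssim n^{-s_\ga},
\qquad
0\le\int_0^1\eta_*(U(t,x))\,dx-\eta_*(\langle U\rangle)\lesssim(1+t)^{-s_\ga}.
\]
The constants depend only on $\ga$ and $M$.
\end{corollary}

\begin{proof}
It suffices to consider large $n$ and $t$. The function $U(nt,nx)$ is an entropy solution bounded by $M$. Apply Theorem \ref{thm:main} to it, with $K=[1,2]\times[0,1]$ and $h=(0,y/n)$ for $y\in[0,1]$. By periodicity this gives
\[
\frac1n\int_n^{2n}\int_0^1|U(t,x+y)-U(t,x)|\,dx\,dt\lesssim n^{-s_\ga}.
\]
Integrating in $y$ proves the first estimate.

Call $\mathcal E(t)$ the excess energy appearing in the second estimate. On the convex set $\{|m|\le M\rho,\ 0\le\rho\le M^{2\nu}\}$ the function $\eta_*$ is convex and Lipschitz. Thus $0\le\mathcal E(t)\lesssim\|U(t)-\langle U\rangle\|_{L^1(0,1)}$. By the energy inequality, $\mathcal E$ agrees almost everywhere with a nonincreasing function. Hence, for almost every $t\ge2n$,
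\[
\mathcal E(t)\le\frac1n\int_n^{2n}\mathcal E(t')\,dt'\lesssim n^{-s_\ga},
\]
and we take $n=\lfloor t/2\rfloor$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMT} F. Ancona, E. Marconi, L. Talamini: On the structure of entropy dissipation and regularity for quasi-entropy solutions to 1d scalar conservation laws and to isentropic Euler system with $\gamma=3$. arXiv:2601.03739 (2026).

\bibitem{CF} G.-Q. Chen, H. Frid: Decay of entropy solutions of nonlinear conservation laws. \emph{Arch. Ration. Mech. Anal.} \textbf{146} (1999), 95--127.

\bibitem{DW} C. De Lellis, M. Westdickenberg: On the optimality of velocity averaging lemmas. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{20} (2003), 1075--1085.

\bibitem{DCL} X. Ding, G.-Q. Chen, P. Luo: Convergence of the Lax--Friedrichs scheme for isentropic gas dynamics I, II. \emph{Acta Math. Sci.} \textbf{5} (1985); part III by G.-Q. Chen, \emph{ibid.} \textbf{6} (1986).

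\bibitem{Di} R. J. DiPerna: Convergence of the viscosity method for isentropic gas dynamics. \emph{Comm. Math. Phys.} \textbf{91} (1983), 1--30.

\bibitem{Er} A. Erd\'elyi, W. Magnus, F. Oberhettinger, F. G. Tricomi: \emph{Higher transcendental functions}, Vol. I. McGraw-Hill, 1953.

\bibitem{GL} J. Glimm, P. D. Lax: Decay of solutions of systems of nonlinear hyperbolic conservation laws. \emph{Mem. Amer. Math. Soc.} \textbf{101} (1970).

\bibitem{Gd} W. Golding: Unconditional regularity and trace results for the isentropic Euler equations with $\gamma=3$. \emph{SIAM J. Math. Anal.} \textbf{55} (2023).

\bibitem{Go1} F. Golse: Nonlinear regularizing effect for conservation laws. In \emph{Hyperbolic problems: theory, numerics and applications}, Proc. Sympos. Appl. Math. \textbf{67}, Amer. Math. Soc., 2009.

\bibitem{Go2} F. Golse: Nonlinear regularizing effect for hyperbolic partial differential equations. In \emph{XVIth International Congress on Mathematical Physics}, World Scientific, 2010.

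\bibitem{GP} F. Golse, B. Perthame: Optimal regularizing effect for scalar conservation laws. \emph{Rev. Mat. Iberoam.} \textbf{29} (2013), 1477--1504.

\bibitem{JP} P.-E. Jabin, B. Perthame: Regularity in kinetic formulations via averaging lemmas. \emph{ESAIM Control Optim. Calc. Var.} \textbf{8} (2002), 761--774.

\bibitem{LNT} J. A. Le\'on, D. Nualart, S. Tindel: Young differential equations with power type nonlinearities. \emph{Stochastic Process. Appl.} \textbf{127} (2017), 3042--3067. The numbering used here is that of the arXiv version of June 2016.

\bibitem{LPS} P.-L. Lions, B. Perthame, P. E. Souganidis: Existence and stability of entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian coordinates. \emph{Comm. Pure Appl. Math.} \textbf{49} (1996), 599--638.

\bibitem{LPT} P.-L. Lions, B. Perthame, E. Tadmor: Kinetic formulation of the isentropic gas dynamics and $p$-systems. \emph{Comm. Math. Phys.} \textbf{163} (1994), 415--431.

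\bibitem{Ta} L. Tartar: Compensated compactness and applications to partial differential equations. In \emph{Nonlinear analysis and mechanics: Heriot--Watt Symposium}, Vol. IV, Pitman, 1979, 136--212.

\bibitem{Wa} G. N. Watson: \emph{A treatise on the theory of Bessel functions}, 2nd ed. Cambridge University Press, 1944.

\end{thebibliography}

\end{document}
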